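\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\bq}{\mathbb Q}
\newcommand{\bp}{\mathbb P}
\newcommand{\co}{\mathcal O}
\newcommand{\cx}{\mathcal X}
\newcommand{\cy}{\mathcal Y}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\speci}{sp}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\coker}{coker}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{conjecture}{Conjecture}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Invariant cycles on Calabi--Yau threefolds]{On monodromy, weights and local invariant cycles for Calabi--Yau threefolds}
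\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020 Mathematics Subject Classification 14F20, 14F30, 14G20, 14J32}

\begin{abstract}
Let $X$ be a smooth projective threefold of Kodaira dimension zero over a $p$-adic field. We prove the $l$-adic and $p$-adic monodromy weight conjectures for $X$ if it has degenerate reduction, which is the case unless its essential skeleton over large fields is a single point. For arbitrary reduction we prove them away from the Frobenius eigenvalues of Tate type, and deduce the remaining part from the Tate conjecture for divisors. In particular, the $p$-adic specialization map of a strictly semistable model of $X$ is surjective in every slope other than $2$. There is no restriction on $p$, and neither semistable reduction nor resolution of singularities in dimension four is assumed.
\end{abstract}

\maketitle

\section{\bf Introduction}

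\subsection{} Let $K$ be a finite extension of $\bq_p$ with ring of integers $R$, residue field $k=\mathbb F_q$ and inertia group $I$. Let $X$ be a smooth, projective, geometrically connected variety over $K$. For a prime $l$ put $H^i_l(X)=H^i(X_{\bar K},\bq_l)$ if $l\ne p$, and $H^i_p(X)=D_{pst}(H^i(X_{\bar K},\bq_p))$. These are Weil--Deligne representations. They carry a monodromy operator $N$ and a filtration $W$ by Frobenius weights.

\begin{conjecture}[``monodromy weight conjecture'']\label{mw}
For all $i$ and all $r\ge1$ the map
\begin{equation}\label{Nr}
N^r:\Gr^W_{i+r}H^i_l(X)\longrightarrow \Gr^W_{i-r}H^i_l(X)(-r)
\end{equation}
is bijective.
\end{conjecture}

For a regular, proper, flat $R$-scheme $\cx$ with generic fibre $X$ there are specialization maps
$$\speci:H^i(\cx_{\bar s},\bq_l)\to H^i(X_{\bar K},\bq_l)^I,\qquad
\speci':H^i_{rig}(\cx_s/k)\to D_{crys}(H^i(X_{\bar K},\bq_p)),$$
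where $l\ne p$. The second is due to Chiarellotto \cite{chia} in the semistable case and to Wu \cite{wu} in general. The local invariant cycle theorem is the conjectural surjectivity of these maps. Wu proved that for semistable $\cx$ the map $\speci'$ is bijective in slopes $[0,1)$. The obstacle to surjectivity in all slopes is Conjecture \ref{mw}.

The conjecture is known in dimension at most two \cite{rz,mok,nak}. In higher dimension the known cases include complete intersections in toric varieties \cite{scholze,bkv} and, for $l\neq p$, in abelian varieties \cite{wear}. See also \cite{iz} for hyper-K\"ahler varieties and \cite{wide} for degenerations that can be compared with degenerations in characteristic zero. The work closest to ours is that of T.~Ito \cite{ito}. He treats threefolds with a projective strictly semistable model such that $H^2$ of every component of the special fibre is spanned by divisors.

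\subsection{} We consider all threefolds of Kodaira dimension $\kappa(X)=0$, in particular all Calabi--Yau threefolds. By a \emph{model} of $X$ we mean a normal, integral, projective, flat $R$-scheme $\cx$ with a birational morphism $\cx_K\to X$. A variety is \emph{uniruled} if it is the image of a generically finite rational map from a product $S\times\bp^1$; the map may be inseparable.

\begin{defi}
$X$ has \emph{degenerate reduction} if, for every finite extension $L/K$, all components of the geometric special fibre of every model of $X_L$ are uniruled.
\end{defi}

This is the analogue of types II and III for K3 surfaces. A Frobenius eigenvalue is of \emph{Tate type} if it is a root of unity times an integral power of $q$. Every Frobenius module is the sum of its Tate part and its non-Tate part, and $N$ respects this decomposition. Our main result is the following.

\begin{theorem}\label{main}
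Let $X$ be a smooth projective threefold over $K$ with $\kappa(X)=0$. Let $l$ be any prime, possibly equal to $p$.
\begin{enumerate}
\item The map \eqref{Nr} is bijective, except possibly on the Tate part for $(i,r)=(3,1)$.
\item If $X$ has degenerate reduction, then Conjecture \ref{mw} holds for $X$.
\item For arbitrary reduction, Conjecture \ref{mw} for $X$ follows from the Tate conjecture for divisors on threefolds over finite fields.
\end{enumerate}
\end{theorem}

The hypothesis in (2) can be checked on the essential skeleton. This is the closure of the set of divisorial points at which the weight function of Musta\c t\u a and Nicaise \cite{mn} is minimal.

\begin{prop}\label{criteria}
Let $X$ be as in Theorem \ref{main}, and suppose that it does not have degenerate reduction. Then for every sufficiently large finite extension $L/K$, the essential skeleton of $X$ over $\hat L^{ur}$ is a single point. Moreover $\Gr^W_2H^3_l(X)$ is of Tate type.
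\end{prop}

\begin{cor}[``local invariant cycle theorem'']\label{lict}
Let $\cx$ be regular, proper and flat over $R$, with generic fibre $X$ as in Theorem \ref{main}.
\begin{enumerate}
\item If $\cx$ is strictly semistable, then $\speci'$ is surjective for $i\ne3$. For $i=3$ it is surjective in every slope other than $2$.
\item If $X$ has degenerate reduction, then $\speci$ is surjective for all $i$ and all $l\ne p$. If $\cx$ is also strictly semistable, then $\speci'$ is surjective for all $i$.
\end{enumerate}
\end{cor}

\begin{cor}\label{indep}
Let $X$ be as in Theorem \ref{main}, with degenerate reduction and $h^{1,0}=h^{2,0}=0$. Then the Frobenius semisimplification of the Weil--Deligne representation $H^3_l(X)$ is independent of $l$, including $l=p$.
\end{cor}

We do not prove Conjecture \ref{mw} unconditionally for every Calabi--Yau threefold. When a non-uniruled component exists, the Tate part of $N:\Gr_4^W\to\Gr_2^W$ remains conditional; see Remark \ref{last}.

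Beyond Ito's case, one must show that the cup product is nondegenerate on a certain space of transcendental classes on the double surfaces of the special fibre. The Hodge index theorem says nothing about such classes. We prove that they are confined to a single chain of surfaces of Kodaira dimension zero, where nondegeneracy can be computed directly. In residue characteristic zero, structure of this kind comes from the minimal model program \cite{kollar,nx}. In mixed characteristic the corresponding results of \cite{hw} assume $p>5$ and resolution in dimension four. We use instead an extension theorem for pluricanonical forms on double surfaces. Its proof combines the induction from Siu's work on plurigenera \cite{siu} with Bhatt's vanishing theorem \cite{bhatt}, through a codimension two version of the lifting theorem \cite[Thm.~7.2]{bmp}.

Section \ref{prelim} contains preliminaries and reduces Theorem \ref{main} to the nondegeneracy statement. The extension theorem is proved in Section \ref{ext}, and the results above in Section \ref{proofs}.

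\section{\bf Preliminaries on transcendental classes and weights}\label{prelim}

\subsection{Transcendental classes} For smooth projective varieties over $\bar k$, let $H^*$ denote $l$-adic cohomology, or rational crystalline cohomology if $l=p$. We omit Tate twists. Frobenius is taken over a finite field of definition of all the data. Varieties of dimension at most three have smooth projective models by \cite{cp}.

Let $\NS(W)\subseteq H^2(W)$ be the span of the divisor classes. Let $T(W)\subseteq H^2(W)$ be the space of classes of degree zero on every curve. Numerical and homological equivalence agree for divisors, so $\NS(W)\cap T(W)=0$. The non-Tate part of $H^2(W)$ lies in $T(W)$. Call $W$ \emph{split} if $H^2(W)=\NS(W)\oplus T(W)$. A surface is split, and the cup product on its $T$ is nondegenerate.

If $W$ satisfies the Tate conjecture for divisors, then $\NS(W)$ is the whole Tate part of $H^2(W)$, for every $l$, by \cite[Thm.~2.9]{tate} and \cite{km}. In that case $W$ is split and $T(W)$ has no Tate part.

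\begin{lemma}\label{birational}
The spaces $T$ and $H^2/\NS$ are contravariantly functorial for rational maps, whenever the composite is defined. Let $g:W'\dashrightarrow W$ be dominant and generically finite.
\begin{enumerate}
\item $g^*$ is injective on both spaces, and $W$ is split if $W'$ is.
\item Suppose that $g$ is invariant under a finite group $G$ acting on $W'$, and that $\bar k(W')^G$ is purely inseparable over $\bar k(W)$. Then $g^*$ identifies both spaces for $W$ with the $G$-invariants of those for $W'$.
\end{enumerate}
\end{lemma}

\begin{proof}
A cycle $Z$ of codimension $\dim W$ on $W'\times W$ gives a map $Z^*:H^2(W)\to H^2(W')$. It preserves divisor classes and its transpose preserves curve classes. So it acts on $H^2/\NS$ and on $T$.

Suppose that $Z$ does not dominate $W'$. Passing to alterations of its components and of their images in $W'$, we see that $Z^*$ factors through Gysin maps from $H^0$ of divisors. Hence $Z^*$ lands in $\NS(W')$ and acts by zero on both spaces. Thus the action of any $Z$ depends only on its class over the generic point of $W'$.

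Applied to graphs, this gives functoriality. It also shows that $g_*g^*=\deg g$, and in case (2) that $g^*g_*$ is a positive multiple of $\sum_{\gamma\in G}\gamma^*$. Both assertions follow, since $W$ is split exactly when the natural map $T\to H^2/\NS$ is bijective.
\end{proof}

In particular $T=0$ for a uniruled surface, and a uniruled threefold is split.

\begin{lemma}\label{uniruled}
Let $Y$ be a smooth projective uniruled threefold. There is a nondegenerate quadratic form $Q$ on $T(Y)$ with the following property. Let $D$ be a smooth projective model of the residue field of a divisorial valuation of $\bar k(Y)$, and suppose that $D$ is not uniruled.
\begin{enumerate}
\item There is $c_D\in\bq_{>0}$ such that $\int_Dx^2=c_DQ(x)$ for all $x\in T(Y)$.
\item If $\kappa(D)=0$, then $T(D)$ has no Tate part, and either $T(Y)=0$ or the restriction $T(Y)\to T(D)$ is bijective.
\end{enumerate}
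\end{lemma}

\begin{proof}
Choose a dominant map $S\times\bp^1\dashrightarrow Y$ with $S$ a smooth projective surface. It embeds $T(Y)$ in $T(S\times\bp^1)=T(S)$. Let $Q$ be induced by the cup product on $S$.

Extend the valuation to $\bar k(S\times\bp^1)$, and let $D'$ be a model of its residue field. Then $D'$ is generically finite over $D$, so it is not uniruled. By Abhyankar's theorem, exceptional divisors over a smooth variety are ruled. Hence $D'$ is birational to a divisor on $S\times\bp^1$, and this divisor dominates $S$. This gives (1) with $c_D=\deg(D'/S)/\deg(D'/D)$.

For a smooth ample divisor $A\subset Y$, the form $\int_Ax^2$ on $T(Y)$ is therefore a multiple of $Q$; it is zero if $A$ is uniruled. By hard Lefschetz this form is nondegenerate on $H^2(Y)$, and the decomposition $\NS(Y)\oplus T(Y)$ is orthogonal for it. So $Q$ is nondegenerate.

Suppose that $\kappa(D)=0$. By the classification of surfaces, $h^2(\co_D)\le1$. Also $D$ satisfies the Tate conjecture: this is Tate's theorem for abelian surfaces, it is \cite{mp,iik} for K3 surfaces, and in the other cases $H^2=\NS$. Thus $T(D)$ has no Tate part.

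By (1) we have $T(D)=T(Y)\oplus T(Y)^\perp$. Since $Y$ and $D$ are split, \cite{km} shows that the characteristic polynomials of Frobenius on the two summands are rational and independent of $l$. So we may take $l=p$. If a summand has only slope $1$, then it is of Tate type by Kronecker's theorem, hence zero. Both summands are self-dual, so each nonzero one has a slope less than $1$.

The Newton polygon of $H^2(D)$ lies above the Hodge polygon \cite[Thm.~8.39]{bo}. Counting slopes with multiplicity, this gives
$$\sum_{\lambda<1}(1-\lambda)\le h^2(\co_D)\le1.$$
Each simple isocrystal of slope less than $1$ contributes a positive integer to this sum. So at most one of the two summands is nonzero.
\end{proof}

\subsection{The weight spectral sequence}\label{wss} Let $X$ be a smooth projective threefold. Conjecture \ref{mw} is unaffected by finite extensions of $K$. We use de Jong's Galois alterations \cite{dj} in the equivariant semistable form of \cite[Prop.~4.4.1]{vidal}. After enlarging $K$, there are a projective strictly semistable $R$-scheme $\cy$ and a finite group $G$ of $R$-automorphisms of $\cy$ such that:
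\begin{itemize}
\item $\cy/G$ is a model of $X$, which may be chosen to dominate any given model;
\item distinct components of the geometric special fibre in the same $G$-orbit are disjoint.
\end{itemize}
Then $H^3_l(X)$ is a direct summand of $H^3_l(\cy_K)^G$.

Let $Y^{(j)}$ be the disjoint union of the $j$-fold intersections of components of $\cy_{\bar s}$. Signs are fixed by ordering the $G$-orbits of components. The weight spectral sequence
$$E_1^{-r,i+r}=\bigoplus_{a\ge\max(0,-r)}H^{i-r-2a}(Y^{(2a+r+1)})\Longrightarrow H^i_l(\cy_K)$$
is $G$-equivariant and degenerates at $E_2$. Its differential $d_1$ consists of signed restriction maps $\rho$ and their transposes, the Gysin maps. The operator $N$ is induced by identity maps between summands. See \cite{rz} for $l\ne p$, and \cite{mok,nak} with the comparison theorem \cite{tsuji} for $l=p$. Put
$$T^1=T(Y^{(1)})^G,\qquad T^2=T(Y^{(2)})^G,\qquad Z=\rho(T^1)^\perp\subseteq T^2.$$

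\begin{prop}\label{reduction}
Suppose that the cup product is nondegenerate on $Z$. Then the conclusion of Theorem \ref{main}(1) holds for $X$. If in addition the components of $(\cy/G)_{\bar s}$ have split smooth models, then Conjecture \ref{mw} holds for $X$.
\end{prop}

\begin{proof}
We follow \cite[\S4]{ito}. For $i\ne3$, the Lefschetz theorems reduce the conjecture to surfaces, where it is known. For $i=3$ and $r=3$, we need the cup product to be nondegenerate on $\rho H^0(Y^{(3)})\subseteq H^0(Y^{(4)})$. This subspace is defined over $\bq$, and the form is positive definite there. For $r=2$ we need the same for $\rho H^1(Y^{(2)})\subseteq H^1(Y^{(3)})$. This subspace comes from an abelian subvariety of the polarized Jacobian of $Y^{(3)}$, so the form is again nondegenerate.

It remains to treat $N:E_2^{-1,4}\to E_2^{1,2}$ on $G$-invariants. Its non-Tate part is the non-Tate part of the natural map
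\begin{equation}\label{trans}
Z\longrightarrow T^2/\rho(T^1).
\end{equation}
This map is bijective by hypothesis, which proves the first assertion.

Under the additional hypothesis, Lemma \ref{birational} gives $H^2(Y^{(1)})^G=\NS^G\oplus T^1$. Dually, $H^4(Y^{(1)})^G$ is the direct sum of the invariant curve classes and the annihilator of $\NS^G$. The first summand is identified with invariant curves modulo numerical equivalence. So the even rows of $E_1^G$ split, compatibly with $d_1$ and $N$, into an algebraic part and a transcendental part.

On the transcendental part our map is \eqref{trans}. The algebraic part is the $G$-invariant part of the analogous complex of cycles modulo numerical equivalence, with scalars extended. In dimension at most three, these cycles satisfy hard Lefschetz and the Hodge--Riemann relations, by the Hodge index theorem. Over $\mathbb R$ they therefore form a polarized bigraded Lefschetz module with differential. The cohomology of such a module is again a bigraded Lefschetz module \cite[Thm.~4.5]{gn}, so $N$ is bijective on the algebraic part. For threefolds this argument is carried out explicitly in \cite[\S4]{ito}.
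\end{proof}

\section{\bf Extension of pluricanonical forms}\label{ext}

In this section we replace $K$ by $\hat K^{ur}$, so that $(R,\fm)$ has residue field $\bar k$. Let $X$ be a smooth projective threefold and $\cx$ a model. A \emph{component} means a reduced irreducible component of the special fibre. A \emph{node} is a regular point of codimension two of $\cx$ that lies on exactly two components, whose local equations generate its maximal ideal.

\subsection{A lifting lemma} Let $M$ be a line bundle on an integral projective variety $D$ over $\bar k$. Let $B^0(D,M)$ be the space of rational sections of $\omega_D\otimes M$ which, for every alteration $f:D'\to D$ with $D'$ normal, are traces of elements of $H^0(D',\omega_{D'}\otimes f^*M)$. This space does not change under pullback by a projective birational morphism. It is functorial for nonzero maps $M\to M'$.

Write $V^+$ for an absolute integral closure of an integral scheme $V$. We use three known results.

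\begin{itemize}
\item[(a)] Let $V$ be integral and projective over $R$ or $\bar k$, and let $L$ be big and semiample. Then $H^i(R\Gamma_\fm R\Gamma(V^+,L^{-1}))=0$ for $i<\dim V$. See \cite{bhatt} and \cite[Cor.~3.7]{bmp}.
\item[(b)] Let $S$ be smooth and projective over $\bar k$, and let $A$ be a sufficiently large multiple of an ample divisor. Then $B^0(S,A)=H^0(S,K_S+A)$. See \cite[Cor.~4.13, Thm.~5.8]{bmp}.
\item[(c)] For such an $S$, the test ideal $\tau(\Delta)$ of an effective $\bq$-divisor is nonzero, decreases as $\Delta$ grows, and equals $\co(-\Delta)$ if $\Delta$ is integral. If $A$ is very ample and $M-K_S-(\dim S)A-\Delta$ is ample, then $\tau(\Delta)\otimes\co(M)$ is globally generated. See \cite[Thm.~4.1]{mus}.
\end{itemize}

\begin{lemma}\label{lift}
Let $\xi\in\cx$ be a node or the generic point of a component. Let $D$ be its closure, and let $B$ be the sum of the components through $\xi$. Let $L$ be a globally generated line bundle on $\cx$ which is big on each component of $B$. Then every element of $B^0(D,L)$ is the residue at $\xi$ of a global section of $\omega_\cx(B)\otimes L$.
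\end{lemma}

\begin{proof}
The bundle $L$ is big on $\cx$, since the image of $\cx$ is flat over $R$ and has a three-dimensional special fibre. For a quasi-coherent sheaf $F$ on $\cx$ put
$$\mathbb H^i(F)=H^i(R\Gamma_\fm R\Gamma(\cx,F\otimes L^{-1})).$$

Suppose that $\xi$ is a node. Write $B=Y+W$, and let $P=Y\cap W$ be the scheme-theoretic intersection. The exact sequences
\begin{equation}\label{mv}
\begin{gathered}
0\to\co_{Y\cup W}\to\co_Y\oplus\co_W\to\co_P\to0,\\
0\to\co_\cx(-B)\to\co_\cx\to\co_{Y\cup W}\to0
\end{gathered}
\end{equation}
give a composite of connecting maps
$$\delta:\mathbb H^2(\co_P)\to\mathbb H^3(\co_{Y\cup W})\to\mathbb H^4(\co_\cx(-B)).$$

Choose an integral closed subscheme $D^+\subset\cx^+$ lying over $D$. By going down, it is contained in integral closed subschemes $Y^+$ and $W^+$ lying over $Y$ and $W$. These three schemes are absolute integral closures of $D$, $Y$ and $W$. The sequences \eqref{mv} map to the analogous sequences for $Y^+,W^+\subset\cx^+$. By (a),
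$$\mathbb H^2(\co_{Y^+})=\mathbb H^2(\co_{W^+})=\mathbb H^3(\co_{\cx^+})=0.$$
So the analogue of $\delta$ on $\cx^+$ is injective. Hence $\ker\delta$ maps to zero in $\mathbb H^2(\co_{Y^+\cap W^+})$, and therefore in $\mathbb H^2(\co_{D^+})$.

By Serre duality, an element $\eta\in B^0(D,L)$ is a functional on $H^2(D,L^{-1})$. It vanishes on every class that dies on a finite cover of $D$. Its pullback to $\mathbb H^2(\co_P)$ therefore vanishes on $\ker\delta$. It follows that this pullback extends to a homomorphism from $\mathbb H^4(\co_\cx(-B))$ to the injective hull of the $R$-module $\bar k$.

By Grothendieck duality and local duality over the complete ring $R$, this homomorphism is a section $s$ of $\omega_\cx(B)\otimes L$. The transpose of $\delta$ is induced by the maps $\omega_\cx(B)\to\omega_{Y\cup W}\to\omega_P$, whose composite near $\xi$ is the iterated residue. Thus $s$ has residue $\eta$.

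If $\xi$ is the generic point of a component $Y$, the same argument applies to $\delta:\mathbb H^3(\co_Y)\to\mathbb H^4(\co_\cx(-Y))$.
\end{proof}

\subsection{The extension theorem}

\begin{defi}\label{conf}
A \emph{configuration} on $\cx$ is a nonempty set $\mathcal C$ of components, together with finitely many points $\xi_j$ whose closures $D_j$ are not uniruled, of one of the following two kinds.
\begin{enumerate}
\item $\mathcal C$ consists of one component, and the only point is its generic point.
\item Each $\xi_j$ is a node on two members of $\mathcal C$, and no two of them lie on the same pair. Each $Y\in\mathcal C$ contains some $\xi_j$. If it contains only one, then there is no rational map $Y\dashrightarrow D_j$ which is defined at $\xi_j$ and restricts to the identity of $D_j$.
\end{enumerate}
\end{defi}

\begin{theorem}\label{extension}
Let $(\mathcal C,\xi_j)$ be a configuration, and put $B=\sum_{Y\in\mathcal C}Y$. There is an ample line bundle $H$ on $\cx$ such that the modules
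$$V_t=H^0(\cx,\co(t(K_{\cx/R}+B))\otimes H),\qquad t\ge0,$$
have the following properties.
\begin{enumerate}
\item For all $t$ and $j$, some element of $V_t$ does not vanish at $\xi_j$.
\item If some $D_j$ has positive Kodaira dimension, then the rank of $V_t$ is unbounded.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $S_j\to D_j$ be a projective resolution. Since $S_j$ is not uniruled, $K_{S_j}$ is pseudoeffective, by the theorem of Miyaoka and Mori and the duality of cones \cite[Thm.~2.22]{fl}.

The divisor $K_{\cx/R}+B$ is Cartier near $\xi_j$. The residue identifies its fibre at $\xi_j$ with the generic fibre of $\omega_{S_j}$. So an element of $V_t$ restricts to a rational section of $\omega_{S_j}^{\otimes t}\otimes H$. Let $V_{t,j}$ be the space of restrictions of those elements of $V_t$ that vanish at $\xi_i$ for all $i\ne j$.

\emph{Step 1: choices.} We make the following choices for every $j$, and drop $j$ from the notation. On $S=S_j$ choose divisors such that:
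\begin{itemize}
\item $A_0$ is very ample;
\item $A_1-K_S-(\dim S+1)A_0$ is ample;
\item $A_2$ and $K_S+A_2$ are very ample, and $B^0(S,A_2)=H^0(S,K_S+A_2)$.
\end{itemize}

Let $J$ be the ideal of $\bigcup_{i\ne j}D_i$ in $\cx$. For $H$ sufficiently ample, the direct image of $\co_S(A_1+A_2)$ embeds in $J\co_{D_j}\otimes H$, and the sections of the latter sheaf lift to $J\otimes H$. Fix such an $H$, the same for all $j$. We obtain a nonzero rational section $z$ of $H(-A_1-A_2)$ on $S$ with
\begin{equation}\label{start}
z\cdot H^0(S,A_1+A_2)\subseteq V_{0,j}.
\end{equation}

Now fix $n\ge1$, and an effective $\bq$-divisor $\Delta\sim_\bq K_S+\varepsilon A_0$ with $0\le\varepsilon\le1/n$. One exists for $\varepsilon=1/n$. Note that $H$ and $z$ do not depend on $n$ or $\Delta$. For $0\le t\le n$ put
$$\fa_t=\tau(t\Delta),\qquad U_t=H^0(S,\fa_t\otimes\co(tK_S+A_1)).$$
By (c), the ideals $\fa_t$ decrease, and $U_t$ generates $\fa_t\otimes\co(tK_S+A_1)$. We claim that for all $j$,
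\begin{equation}\label{claim}
z\cdot U_t\cdot H^0(S,K_S+A_2)\subseteq V_{t+1,j}\qquad(0\le t\le n).
\end{equation}

We argue by induction on $t$. Using \eqref{start} if $t=0$, and the claim for $t-1$ together with $\fa_t\subseteq\fa_{t-1}$ otherwise, we know the following.
\begin{itemize}
\item[(i)] The linear system $V_{t,j}$ maps $S_j$ birationally onto its image.
\item[(ii)] The $\co_S$-module generated by $V_{t,j}$ contains $zu\cdot\co(A_2)$ for every $u\in U_t$.
\end{itemize}

\emph{Step 2: bigness.} Let $\varphi$ be the rational map on $\cx$ defined by $V_t$. Let $\cx'$ be the normalization of its graph, and let $L$ be the line bundle on $\cx'$ generated by $V_t$. By (i), $\varphi$ is defined at every $\xi_j$, and $\cx'\to\cx$ is an isomorphism near these points.

We show that $\varphi(Y)$ has dimension three for every $Y\in\mathcal C$. For a configuration of the first kind this is (i). For the second kind, suppose that $\dim\varphi(Y)\le2$. By (i), $\varphi(Y)=\varphi(D_j)$ for every $\xi_j\in Y$.

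If $Y$ contains two points $\xi_i$ and $\xi_j$, then a nonzero element of $V_{t,j}$ gives a hyperplane that contains $\varphi(D_i)$ but not $\varphi(D_j)$. This is a contradiction. If $Y$ contains only $\xi_j$, compose $\varphi|_Y$ with the inverse of the birational map $\varphi|_{D_j}$. The result is a retraction, which Definition \ref{conf} excludes. Thus $L$ is big on the strict transform of every $Y\in\mathcal C$.

\emph{Step 3: lifting.} Let $D_j'\subset\cx'$ be the closure of $\xi_j$. Choose a projective birational model dominating both $D_j'$ and $S_j$. By (ii), multiplication by $zu$ on this model maps the pullback of $\co(A_2)$ into the pullback of $L$. Hence
$$zu\cdot H^0(S,K_S+A_2)=zu\cdot B^0(S,A_2)\subseteq B^0(D_j',L).$$
By Lemma \ref{lift}, each element of this space is the residue of a section $s$ of $\omega_{\cx'}(B_j)\otimes L$, where $B_j$ is the sum of the components through $\xi_j$.

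Over the points of codimension one of $\cx$, the map $\cx'\to\cx$ is an isomorphism. There we have $B_j\le B$ and $L\subseteq\co(t(K_{\cx/R}+B))\otimes H$. So $s\in V_{t+1}$. For $i\ne j$, some component of $B$ through $\xi_i$ does not occur in $B_j$. Hence $s$, as an element of $V_{t+1}$, vanishes at $\xi_i$. This proves \eqref{claim}. Since $n$ is arbitrary, (1) follows.

\emph{Step 4: growth.} Suppose that $\kappa(S_j)>0$, and choose a pencil in $|mK_{S_j}|$ for some $m$. For a section $\sigma$ in this pencil, take $\Delta=\operatorname{div}(\sigma)/m$ and $t=n=mb$. Then $U_t=\sigma^bH^0(S,A_1)$. By \eqref{claim}, the space $V_{mb+1,j}$ contains $\sigma^b$ times a fixed nonzero rational section, for every $\sigma$ in the pencil. For $b=p^e-1$, these powers span a space of dimension $p^e$. This proves (2).
\end{proof}

\subsection{Kodaira dimension zero} Suppose now that $\kappa(X)=0$. By the minimal model program and abundance for threefolds in characteristic zero \cite{flips}, there is a birational contraction $X_{\bar K}\dashrightarrow X_{min}$, where $X_{min}$ is terminal and $mK_{X_{min}}\sim0$ for some $m\ge1$. Let $\Omega$ be a generator of $H^0(X,mK_X)$, viewed as a rational section of $\co(mK_{\cx/R})$. The \emph{weight} of a component $Y$ of multiplicity $\mu_Y$ is
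$$\wt(Y)=\frac{1+\ord_Y(\Omega)/m}{\mu_Y}.$$
It depends only on the valuation $\ord_Y$. Up to normalization, it is the weight function of \cite{mn}.

\begin{cor}\label{minimal}
Let $\kappa(X)=0$, and let $(\mathcal C,\xi_j)$ be a configuration on $\cx$. Then $\kappa(D_j)\le0$ for all $j$, and $\mathcal C$ is exactly the set of components of $\cx$ of minimal weight.
\end{cor}

\begin{proof}
Let $\mathcal H$ be the $K$-span of all the modules $\Omega^{-b}V_{mb}$, $b\ge0$, inside the rational sections of $H$. The map $\cx_{\bar K}\dashrightarrow X_{min}$ extracts no divisors, and $\Omega$ generates $\co(mK_{X_{min}})$. So $\mathcal H\otimes_K\bar K$ embeds in the space of sections of the transform of $H$ on $X_{min}$. Hence $\mathcal H$ is finite-dimensional. The same argument, applied to each residue class of $t$ modulo $m$, bounds the rank of $V_t$. Theorem \ref{extension}(2) now gives $\kappa(D_j)\le0$.

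Let $Y\in\mathcal C$, and let $W$ be any component. Put $\epsilon=0$ if $W\in\mathcal C$, and $\epsilon=1$ otherwise. For $t=mb$, Theorem \ref{extension}(1) gives an element $\Omega^bh\in V_t$ that does not vanish along $Y$. Thus
$$t\wt(Y)+\frac{\ord_Y(h)}{\mu_Y}=0,\qquad
t\Big(\wt(W)-\frac{\epsilon}{\mu_W}\Big)+\frac{\ord_W(h)}{\mu_W}\ge0.$$
The functions $\ord_Y/\mu_Y$ and $\ord_W/\mu_W$ define norms on the finite-dimensional space $\mathcal H$ over the complete field $K$. These norms are equivalent, so the difference of the two functions is bounded on $\mathcal H\setminus\{0\}$. Letting $t\to\infty$ gives $\wt(W)\ge\wt(Y)+\epsilon/\mu_W$, as required.
\end{proof}

\section{\bf Proof of the main results}\label{proofs}

Let $X$ be as in Theorem \ref{main}, with $K$ again finite over $\bq_p$.

\subsection{The case $h^{2,0}\ne0$}\label{irregular} Let $X'$ be the index one cover of $X_{min}$. It has rational Gorenstein singularities and trivial canonical bundle. Hence
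$$h^1(\co_{X'})=h^2(\co_{X'})\ge h^{2,0}(X)>0.$$
By \cite[Thm.~8.3]{kaw}, the Albanese map of $X'$ becomes a product after a finite \'etale base change. So, after enlarging $K$, the threefold $X$ is rationally dominated by the product of an abelian variety and a smooth projective variety of dimension at most two. Conjecture \ref{mw} holds for such a product. It is preserved by blowing up points and smooth curves, and it passes to direct summands. Hence it holds for $X$.

\subsection{General case} Choose $\cy$ and $G$ as in \S\ref{wss}. Let $\cx_0$ be the base change of $\cy/G$ to the ring of integers of $\hat K^{ur}$.

Define a graph $\Gamma$ as follows. Its vertices $v$ are the components $Y_v$ of $\cx_0$, that is, the $G$-orbits of components of $Y^{(1)}$. Its edges $e$ are the $G$-orbits of components of $Y^{(2)}$ whose image in $\cx_0$ is not uniruled. The generic point $\zeta_e$ of this image lies on exactly two components, the ends of $e$. They are distinct, because components of $\cy_{\bar s}$ in the same orbit are disjoint.

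If $\tilde Y$ lies over $Y_v$, then the normal variety $\tilde Y/\mathrm{Stab}(\tilde Y)$ maps to $Y_v$ by a universal homeomorphism. So, for an end $v$ of $e$, the normalization of $Y_v$ has a unique point over $\zeta_e$. Its residue field is purely inseparable over that of $\zeta_e$. Let $D_{v,e}$ be a smooth projective model of this field.

Let $T_v$ be the space $T$ of a smooth model of $Y_v$, and put $T_e=T(D_{v,e})$. By Lemma \ref{birational}, $T_e$ does not depend on the choice of the end $v$, and
$$T^1=\bigoplus_vT_v,\qquad T^2=\bigoplus_eT_e.$$
The map $\rho$ takes the difference of the restrictions from the two ends of each edge. The cup product on $T^2$ is an orthogonal sum of positive rational multiples of the cup products on the $T_e$.

Call a nonempty subgraph of $\Gamma$ \emph{closed} in either of the following cases.
\begin{enumerate}
\item It is a single vertex $v$, and $Y_v$ is not uniruled.
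\item It has no isolated vertex, and whenever a vertex $v$ lies on only one of its edges $e$, the restriction $T_v\to T_e$ is not surjective.
\end{enumerate}
For example, every cycle in $\Gamma$ is closed.

\begin{lemma}\label{unique}
$\Gamma$ has at most one closed subgraph. If $e$ is an edge of this subgraph and $v$ is an end of $e$, then $\kappa(D_{v,e})=0$.
\end{lemma}

\begin{proof}
The local scheme of $\cx_0$ at $\zeta_e$ is excellent, normal and two-dimensional. By \cite{lipman} it has a projective resolution, which is an isomorphism away from the closed point, on which the reduced special fibre has simple normal crossings. After one more blowup, the strict transforms of the two ends of $e$ are disjoint. This resolution is the blowup of an ideal supported at the closed point.

Extend each of these ideals to an ideal of $\cx_0$ supported on the closure of $\zeta_e$. Let $\cx$ be the normalized blowup of their product. It is a model which induces the chosen resolution at every $\zeta_e$.

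The fibre of $\cx$ over $\zeta_e$ is connected. So the two ends of $e$ are joined by a nonempty chain of distinct exceptional components, with consecutive members meeting at nodes over $\zeta_e$. Fix such a chain for each $e$. The residue fields of its nodes are finite over that of $\zeta_e$, so their closures are not uniruled. The closure of the node on $Y_v$ is birational to $D_{v,e}$.

Given a closed subgraph, replace each edge by its chain. The result is a configuration on $\cx$. Indeed, each exceptional component used contains two of the chosen nodes, and a rational retraction of $Y_v$ onto $D_{v,e}$ would make $T_v\to T_e$ surjective.

The set of components of this configuration determines the subgraph. By Corollary \ref{minimal} it is the set of components of minimal weight, which proves uniqueness. The same corollary gives $\kappa(D_{v,e})\le0$, and a surface that is not uniruled has $\kappa\ge0$.
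\end{proof}

\begin{prop}\label{nondeg}
If $Z\ne0$, then every $Y_v$ is uniruled. If $h^{2,0}(X)=0$, then the cup product is nondegenerate on $Z$.
\end{prop}

\begin{proof}
Let $c=(c_e)$ be a nonzero element of $Z$. Its support, formed by the edges with $c_e\ne0$ and their ends, is closed. Indeed, if $v$ lies on only one such edge $e$, then $c_e$ is orthogonal to the image of $T_v$ in $T_e$, so this image is proper.

By Lemma \ref{unique}, all nonzero elements of $Z$ therefore have the same support $\Gamma_0$, and there is no other closed subgraph. In particular every $Y_v$ is uniruled.

If $\Gamma_0$ contains a cycle, then it equals that cycle. Otherwise it is a forest. A path joining two leaves of one of its trees is then closed, so $\Gamma_0$ equals that path. By Lemmas \ref{unique} and \ref{uniruled}(2), for every edge $e$ of $\Gamma_0$ and each end $v$ of $e$, either $T_v=0$ or $T_v\to T_e$ is bijective. There are two cases.

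\emph{Case 1: $T_v=0$ for some vertex of $\Gamma_0$.} If $\Gamma_0$ is a path, this holds at both of its ends. So we can traverse $\Gamma_0$ as
$$v_0,\ e_1,\ v_1,\ \dots,\ e_n,\ v_n,\qquad T_{v_0}=T_{v_n}=0,$$
where $v_0=v_n$ if $\Gamma_0$ is a cycle. For $0<i<n$ we have $T_{v_i}\ne0$. Otherwise $(c_{e_1},\dots,c_{e_i},0,\dots,0)$ would be an element of $Z$ with smaller support.

For such an $i$, identify $T_{e_i}$ and $T_{e_{i+1}}$ with $T_{v_i}$ by restriction. By Lemma \ref{uniruled}(1), the forms induced on them by $T^2$ become $aQ$ and $a'Q$, with $a,a'\in\bq_{>0}$. Orthogonality to $\rho(T_{v_i})$ then reads
$$a\,c_{e_i}=\pm a'\,c_{e_{i+1}},$$
with a sign fixed by the orientations. So $c_{e_{i+1}}$ is obtained from $c_{e_i}$ by a similitude with positive rational multiplier. There is no condition at $v_0$ or $v_n$.

It follows that the projection $Z\to T_{e_1}$ is bijective. The form on $Z$ is a sum of $n$ positive rational multiples of the cup product on $T_{e_1}$. Hence it is nondegenerate.

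\emph{Case 2: $\Gamma_0$ is a cycle, and all its restriction maps are bijective.} We show that $h^{2,0}(X)\ne0$. The map
$$\rho_0:\bigoplus_{v\in\Gamma_0}T_v\longrightarrow\bigoplus_{e\in\Gamma_0}T_e$$
has source and target of the same dimension. It is not surjective, because $c$ is orthogonal to its image. So $\ker\rho_0\ne0$, and by Lemma \ref{uniruled}(2) this kernel has no Tate part.

Since $\Gamma$ has no other cycle, the connected component of $\Gamma$ containing $\Gamma_0$ is obtained by attaching trees to $\Gamma_0$. Let $e$ be an edge of one of these trees, and let $w$ be its end farther from $\Gamma_0$. Then $T_w\to T_e$ is surjective. Otherwise the union of $\Gamma_0$ and the path to $w$ would be a second closed subgraph.

We can therefore extend any element of $\ker\rho_0$ outwards along the trees, and by zero on the rest of $\Gamma$, to an element of $\ker(\rho:T^1\to T^2)$. Thus the latter kernel has a nonzero non-Tate part. This is the non-Tate part of $(E_2^{0,2})^G$, so $H^2_l(\cy_K)^G$ is not of Tate type.

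The $G$-invariant holomorphic $2$-forms on $\cy_K$ are those of $X$. If $h^{2,0}(X)$ were zero, then $H^2_l(\cy_K)^G$ would be spanned by divisor classes, by the Lefschetz $(1,1)$ theorem. It would then be of Tate type. Hence $h^{2,0}(X)\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \S\ref{irregular} we may assume that $h^{2,0}(X)=0$. Propositions \ref{nondeg} and \ref{reduction} give (1). In case (2) every $Y_v$ is uniruled, so its smooth models are split. In case (3) they are split by the Tate conjecture. In both cases the second assertion of Proposition \ref{reduction} applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{criteria}]
Suppose that some model has a non-uniruled component. The corresponding valuation extends to every larger $L$ with a finite extension of residue fields. So a non-uniruled component $Y$ exists over every sufficiently large $L$. Any other divisorial valuation centred on the special fibre occurs together with $Y$ on some model over $\hat L^{ur}$. On that model $\{Y\}$ is a configuration of the first kind. By Corollary \ref{minimal}, the other valuation has strictly larger weight. This proves the first assertion.

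For the second, choose $\cy$ so that $\cy/G$ dominates a model containing $Y$. Then some $Y_v$ is not uniruled, and $Z=0$ by Proposition \ref{nondeg}. So $T^2/\rho(T^1)=0$, and $(E_2^{1,2})^G$ has no non-Tate part.
\end{proof}

\begin{proof}[Proof of Corollary \ref{lict}]
For $l\ne p$ and regular $\cx$, the surjectivity of $\speci$ follows from Conjecture \ref{mw} for $X$; see \cite[\S10]{fm}.

Let $\cx$ be strictly semistable, and now let $Y^{(j)}$ denote the intersections of its components. The map $\speci'$ is induced by the inclusion of $\ker\nu$ in the Hyodo--Steenbrink complex, where $\nu$ is the endomorphism inducing $N$; see \cite[\S3.1]{wu}. The complex $\coker\nu$ has a filtration with graded pieces $W\Omega^\bullet_{Y^{(j+1)}}(-j)[-j]$, $j\ge0$. So $H^a(\coker\nu)_\bq$ has weights at least $a$.

Consider the exact triangle
$$\ker\nu\longrightarrow\operatorname{Cone}(\nu)[-1]\longrightarrow(\coker\nu)(-1)[-1].$$
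The rational cohomology of the middle term in degree $i$ surjects onto $\ker N=D_{crys}(H^i(X_{\bar K},\bq_p))$. Hence the cokernel of $\speci'$ is a quotient of the part of $\ker N$ of weight greater than $i$. By Theorem \ref{main}(1), this part vanishes for $i\ne3$. For $i=3$ it is of Tate type and of weight $4$, hence of slope $2$. By Theorem \ref{main}(2), it vanishes if $X$ has degenerate reduction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{indep}]
By \cite{ochiai}, the alternating sum of the traces of a Weil group element on $H^*_l(X)$ is independent of $l$, including $l=p$. Here $H^1$ and $H^5$ vanish, and the even cohomology is determined by the N\'eron--Severi group and duality. So the traces on $H^3_l(X)$ are independent of $l$. A Frobenius semisimple Weil--Deligne representation for which all the maps \eqref{Nr} are bijective is determined by its traces \cite[Lemma~1.4]{ty}. Theorem \ref{main}(2) completes the proof.
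\end{proof}

\begin{rem}\label{last}
\rm By Lemma \ref{unique}, at most one component $Y_v$ is not uniruled. So Theorem \ref{main}(3) needs the Tate conjecture for at most one threefold, and this threefold has Kodaira dimension at most zero. It is enough that it be split. Equivalently, it is enough that numerical and homological equivalence agree for its one-cycles with coefficients in the coefficient field of $H^*$. We have not been able to remove this condition. It arises already when $X$ reduces to a non-uniruled threefold with ordinary double points: the Tate part of $N$ is then governed by the homological relations among the exceptional curves of a resolution.
\end{rem}

\end{document}
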